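# Lavrentiev's Gap in Autonomous and Polyconvex Variational Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Dirichlet problem for the functional
$$u\mapsto\int_\Omega f(\nabla u)\,dx,\qquad u:\Omega\subset\mathbb R^N\to\mathbb R^m,$$
can have a Lavrentiev gap although $f$ is smooth, real-valued and polyconvex, the boundary datum is smooth, and all maps of finite energy are Hölder continuous. For $N\ge2$, $m\ge4$ and all exponents $2\le p<q$, we construct an integrand of $(p,q)$-growth that has a gap on every bounded Lipschitz domain. The gap is caused by interior singularities, and the minimizers do not belong to $W^{1,q}_{\rm loc}$. Thus neither the absence of cavitation nor any closeness of $q$ to $p$ excludes the phenomenon, in contrast with the convex theory. In these dimensions, we determine all pairs $(p,q)$ for which a gap is possible on a ball. For $N=m\ge4$, we also obtain a gap in a problem where every map of finite energy is a homeomorphism.

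## 1. Introduction

A variational problem exhibits the Lavrentiev phenomenon when Lipschitz competitors cannot approach the least energy available to Sobolev competitors. Minimizers are then necessarily singular, and conforming finite elements do not reach the minimal energy. Ruling the phenomenon out is therefore the first step of most regularity proofs under non-standard growth.

The first examples, due to Lavrentiev [L] and Manià [Man], depend explicitly on the spatial variable, and so do the multidimensional examples of Zhikov [Z] and of Balci, Diening and Surnachev [BDS]. This dependence is needed. Autonomous problems have no gap in one dimension [ASC]. Bousquet [Bo] proved the same in every dimension for scalar Lagrangians that are convex in the gradient. Borowski, Bousquet, Chlebicka, Lledos and Miasojedow [BBCLM] extended his theorem to scalar Lagrangians $f(x,u,\nabla u)$ whose growth does not change too abruptly with $x$. For the double phase functional, the optimal range of exponents was recently completed by Hästö and Ok [HO].

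We ask whether autonomy still prevents the gap for vector-valued maps. Consider
$$E_\Omega(u)=\int_\Omega f(\nabla u)\,dx,$$
where $\Omega\subset\mathbb R^N$ is a bounded Lipschitz open set and $f:\mathbb R^{m\times N}\to\mathbb R$ satisfies
$$|\xi|^p\le f(\xi)\le C(1+|\xi|^q). \tag{$G_{p,q}$}$$

For convex $f$ the known results are positive. Koch, Ruf and Schäffner [KRS] exclude the gap for regular boundary data, with no restriction on $q$ when $p>N-1$. Carozza, Kristensen and Passarelli di Napoli [CKP] prove that minimizers lie in $W^{1,q}_{\rm loc}$ when $f$ is $C^1$, $f-(1+|\xi|^2)^{p/2}$ is convex and $q<Np/(N-1)$.

For systems, however, convexity is too restrictive. The standard substitute is polyconvexity [B1], which means that $f$ is a convex function of the minors of $\xi$. Here cavitation produces a gap [B3, BMu], and so do the related singularities in [AM, BHMR]. All these examples have $p<N$.

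Ball and Mizel [BMi] asked whether the phenomenon can occur in elasticity when the growth of the integrand makes all maps of finite energy continuous; see also [B4]. Two such examples are known. That of Foss, Hrusa and Mizel [FHM] has a singularity at the vertex of a sector, produced by a boundary condition confining the image. That of Almi, Krömer and Molchanova [AKM] relies on a partly free boundary and a global non-interpenetration constraint. To our knowledge, no autonomous polyconvex example with $p>N$ has been published for the Dirichlet problem with smooth data.

**Main results.** We write $W^{1,r}_\varphi(\Omega)$ for the set of maps in $W^{1,r}(\Omega;\mathbb R^m)$ with trace $\varphi$. The singular set $\Sigma_q(u)$ consists of the points of $\Omega$ that have no neighbourhood on which $\nabla u\in L^q$.

**Theorem 1.** *Let $N\ge2$, $m\ge4$ and $2\le p<q<\infty$. There is $f\in C^\infty(\mathbb R^{m\times N})$ satisfying $(G_{p,q})$, with $f-(1+|\xi|^2)^{p/2}$ nonnegative and polyconvex, that has the following property. For every bounded Lipschitz open set $\Omega\subset\mathbb R^N$, there are $\varphi\in C^\infty(\mathbb R^N;\mathbb R^m)$ and $C>0$ such that:*

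*(i) for every $t\ge1$,*
$$\min_{W^{1,p}_{t\varphi}(\Omega)}E_\Omega\le Ct^p\qquad\text{and}\qquad \inf_{W^{1,p}_{t\varphi}(\Omega)\cap W^{1,q}_{\rm loc}(\Omega)}E_\Omega\ge \frac{t^q}{C};$$

*(ii) for large $t$, every minimizer $u$ in $W^{1,p}_{t\varphi}(\Omega)$ satisfies $\mathcal H^{N-2}(\Sigma_q(u))>0$;*

*(iii) there is a continuous $u_*\in W^{1,p}_\varphi(\Omega)$ with $E_\Omega(u_*)<\infty$ such that $E_\Omega(u_k)\to\infty$ whenever $u_k\in W^{1,q}_{\rm loc}(\Omega)$ and $u_k\to u_*$ in $L^1_{\rm loc}(\Omega)$.*

We make three comments.

1. The exponent $p$ can be arbitrarily large, and $q-p$ arbitrarily small. The regularity theorem of [CKP] therefore fails for every $q>p\ge 2$ if convexity is replaced by polyconvexity.
2. The competitors in the lower bound of (i) may be singular at $\partial\Omega$, so the gap is an interior effect. It persists on an open set of Lipschitz boundary data (Remark 7.1).
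3. Quasiconvex problems of $(p,q)$-growth are often studied through the relaxation of $E_\Omega$ from $W^{1,q}_{\rm loc}$, see [Mar, FM, Sc]. By (iii), this relaxation can be infinite at a continuous map of finite energy, even when $p>N$ and $q<Np/(N-1)$.

Together with classical facts, Theorem 1 gives the exact range of exponents.

**Theorem 2.** *Let $N\ge2$, $m\ge4$, $1\le p\le q<\infty$, and let $B\subset\mathbb R^N$ be a ball. The equality*
$$\inf_{W^{1,p}_\varphi(B)}E_B=\inf_{W^{1,\infty}_\varphi(B)}E_B$$
*holds for all polyconvex $f$ satisfying $(G_{p,q})$ and all Lipschitz $\varphi$ if and only if $p=q$ or $q<2$.*

The singularities behind Theorem 1 are also compatible with injectivity.

**Theorem 3.** *Let $m=N\ge4$, $N<p<q$, $s>0$, and let $B\subset\mathbb R^N$ be a ball. There is a polyconvex integrand $f$, equal to $+\infty$ on $\{\det\xi\le0\}$ and smooth on $\{\det\xi>0\}$, where it satisfies*
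$$|\xi|^p+(\det\xi)^{-s}\le f(\xi)\le C(1+|\xi|^q)+(\det\xi)^{-s},$$
*and there is a smooth diffeomorphism $\phi$ of $\overline B$ onto its image, such that*
$$\min_{W^{1,p}_\phi(B)}E_B<\inf_{W^{1,p}_\phi(B)\cap W^{1,q}_{\rm loc}(B)}E_B<\infty .$$
*If $p\ge2N^2$ and $s\ge2N$, every map of finite energy in $W^{1,p}_\phi(B)$ is a homeomorphism of $B$ onto $\phi(B)$.*

Our construction needs four components, and we leave the cases $m=2,3$ open. The integrand of Theorem 3 is not frame-indifferent. In particular, we do not obtain an example in three-dimensional elasticity.

**Methods.** Everything is built on the planar map
$$U(re^{i\theta})=r^\alpha\,(e^{i\theta},e^{2i\theta})\in\mathbb C^2=\mathbb R^4,\qquad 0<\alpha<1 .$$
Its gradients generate a two-dimensional cone $K$ of matrices. Our integrand grows like $|\xi|^p$ along $K$ and like $|\xi|^q$ in all other directions. Designing an integrand around the gradients of a homogeneous map is a familiar way to produce singular minimizers, see Šverák and Yan [SY]. A singular polyconvex minimizer in the plane was recently found by Guerra and Tione [GT]. For a Lavrentiev gap one must prove in addition that every way of removing the singularity is expensive. We do so in three steps.

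First, $K$ is the zero set of a nonnegative, $q$-homogeneous polyconvex function $g$. The reason is that any two distinct tangent planes of the surface $U(\mathbb R^2)$ intersect positively. By the Plücker relation, no nontrivial average of these planes is a plane. This adapts an argument of Šverák [Sv] for $2\times2$ matrices.

Second, an entire solution of $\nabla v\in K$ is either affine or has a singularity of order $\alpha$. A quasiconformal change of variables reduces this statement to a differential inclusion related to the Aviles–Giga functional. The rigidity of that inclusion is due to Lorent and Peng [LP] and Lamy, Lorent and Peng [LLP], building on Jabin, Otto and Perthame [JOP].

Third, a blow-up argument in the manner of Simon [Si] turns this classification into a Morrey inequality in which $g(\nabla v)$ replaces $|\nabla v|^q$. The inequality holds for all $v\in W^{1,q}$, but fails for $U$ when $\alpha<1-2/q$. Hence regular maps of bounded energy cannot approach $U$.

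**Organization of the paper.** Section 2 recalls the cavitation example and defines the new integrand. Section 3 collects the tools we quote. Sections 4, 5 and 6 carry out the three steps above, and Section 7 proves Theorems 1–3. The Appendix contains proofs of two known auxiliary results.

## 2. A classical functional and a new one

Write $x=(x',x'')\in\mathbb R^2\times\mathbb R^{N-2}$. Let $D_R\subset\mathbb R^2$ be the open disc of radius $R$ about $0$, and $D=D_1$. Translations leave autonomous energies unchanged, and the rescaling $u\mapsto\rho^{-1}u(\rho\,\cdot)$ multiplies them by a constant. We may thus assume throughout that
$$Z:=\overline D\times\{|x''|\le1\}\subset\Omega .$$
Let $Q=\{|x''|<1/2\}$. Fix a smooth function $\chi=\chi(x'')$ with values in $[0,1]$, supported in $\{|x''|<1\}$ and equal to $1$ on $Q$. If $N=2$, then $Q$ is a point of measure one and $\chi=1$.

For $\xi\in\mathbb R^{m\times N}$, let $\xi^\flat\in\mathbb R^{4\times2}$ be its upper left block. For $\xi\in\mathbb R^{4\times2}$, let
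$$M(\xi)=\xi e_1\wedge\xi e_2\in\Lambda^2\mathbb R^4\simeq\mathbb R^6$$
be the vector of its $2\times2$ minors, and let $J(\xi)$ be the minor formed from the first two rows. Maps with fewer than $m$ components are completed by zeros.

### 2.1. Cavitation

**Example 2.1** (after Ball and Murat [BMu]). Let $1\le p<2$ and $f(\xi)=|\xi|^p+|J(\xi^\flat)|$. This integrand is polyconvex and satisfies $(G_{p,2})$. Put $u=\chi(x'')\,x'/|x'|$ and $\varphi=\chi(x'')\psi(x')$, where $\psi$ is smooth and equals $x'/|x'|$ outside $D$. Then $u\in W^{1,p}_\varphi(\Omega)$ and $J(\nabla u^\flat)=0$ a.e., so $E_\Omega(tu)=Ct^p$.

Now let $v\in W^{1,\infty}_{t\varphi}(\Omega)$, extended by $t\varphi$. The function $J(\nabla v^\flat)$ vanishes a.e. outside $\Omega$, and its integral over each plane $\mathbb R^2\times\{x''\}$ with $x''\in Q$ equals $\pi t^2$. Hence $E_\Omega(v)\ge\pi t^2|Q|$, and there is a gap for large $t$.

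This argument requires $p$ to be smaller than the order of some minor. It is therefore unavailable when $p\ge N$.

### 2.2. The new integrand

Fix $2\le p<q$ and choose $\alpha$ with
$$1-\frac2p<\alpha<\gamma:=1-\frac2q. \tag{2.1}$$
Identify $\mathbb R^2$ with $\mathbb C$ and set
$$w(x)=|x|^{\alpha-1}x,\qquad H(y)=\frac{y^2}{|y|},\qquad U=(w,\,H\circ w).$$
By (2.1), $U\in W^{1,p}_{\rm loc}(\mathbb R^2;\mathbb R^4)$, and $U$ is not $\gamma$-Hölder continuous near $0$.

For $n\in\mathbb S^1$, define the real-linear maps
$$A(n)=I-(1-\alpha)\,n\otimes n,\qquad G(n):\eta\mapsto\tfrac32\,n\eta-\tfrac12\,n^3\bar\eta,\qquad P(n)=\begin{pmatrix}A(n)\\ G(n)A(n)\end{pmatrix}.$$
Then $\nabla w(x)=|x|^{\alpha-1}A(x/|x|)$ and $\nabla H(y)=G(y/|y|)$. Consequently $\nabla U(x)=|x|^{\alpha-1}P(x/|x|)$ lies in the closed cone
$$K=\{\lambda P(n):\ \lambda\ge0,\ n\in\mathbb S^1\}\subset\mathbb R^{4\times2}.$$

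Let $\mathcal K\subset\mathbb R^{4\times2}\times\Lambda^2\mathbb R^4$ be the closed convex hull of $\{(\xi,M(\xi)):\xi\in K\}$. Define
$$\mathcal G(\xi,\Theta)=\min_{(\xi',\Theta')\in\mathcal K}\Big(|\xi-\xi'|^q+|\Theta-\Theta'|^{q/2}\Big),\qquad g(\xi)=\mathcal G(\xi,M(\xi)).$$
The function $\mathcal G$ is convex, because $q>2$ and $\mathcal K$ is convex. Let $\mathcal G_1$ be its convolution with an even smooth probability kernel supported in the unit ball, and put $g_1(\xi)=\mathcal G_1(\xi,M(\xi))$. Then $g_1$ is smooth and polyconvex. The Jensen and triangle inequalities give
$$g\le g_1\le2^q(g+1). \tag{2.2}$$
The integrand of Theorem 1 is
$$f(\xi)=(1+|\xi|^2)^{p/2}+g_1(\xi^\flat). \tag{2.3}$$

## 3. Preliminaries

### 3.1. Minors

Let $v$ be a planar map of class $W^{1,2}_{\rm loc}$. Since $\det\nabla v$ is a divergence, its integral over a disc depends only on the values of $v$ near the boundary circle. For the same reason,
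$$\Big|\int\eta\,\det\nabla v\Big|\le\int|\nabla\eta|\,|v|\,|\nabla v|\qquad\text{for all }\eta\in C_c^\infty. \tag{3.1}$$

**Lemma 3.1.** *Let $O\subset\mathbb R^N$ be open, and let $v_k\rightharpoonup v$ in $W^{1,2}_{\rm loc}(O;\mathbb R^m)$. Then*
$$\int_Og(\nabla v^\flat)\le\liminf_{k\to\infty}\int_Og(\nabla v_k^\flat),$$
*and the same holds for $g_1$.*

*Proof.* The fields $F_k=(\nabla v_k^\flat,M(\nabla v_k^\flat))$ converge in distributions to the corresponding field $F$ of $v$, see [B1]. For a mollifier $\varrho_\varepsilon$, this gives $F_k*\varrho_\varepsilon\to F*\varrho_\varepsilon$ pointwise. If $O'\Subset O$ and $\varepsilon$ is small, Jensen's inequality yields $\int_{O'}\mathcal G(F_k*\varrho_\varepsilon)\le\int_O\mathcal G(F_k)$. Apply Fatou's lemma as $k\to\infty$ and again as $\varepsilon\to0$, and let $O'$ exhaust $O$. The proof for $\mathcal G_1$ is identical. ∎

### 3.2. Quasiregular maps

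A map $v\in W^{1,2}_{\rm loc}(\mathbb R^2;\mathbb R^2)$ is quasiregular if $|\nabla v|^2\le C\det\nabla v$ a.e. We use two standard facts, see [AIM, Chapters 3 and 5].

**(Q1)** A quasiregular map is continuous. Unless it is constant, it has discrete fibres and $\det\nabla v>0$ a.e.

**(Q2)** An injective quasiregular map $v$ of $\mathbb R^2$ is a homeomorphism onto $\mathbb R^2$. Both $v$ and $v^{-1}$ preserve null sets. Right composition with either of them preserves $W^{1,2}_{\rm loc}(\mathbb R^2)$, and the chain rule holds.

### 3.3. A rigid differential inclusion

**Proposition 3.2** ([LLP] combined with [JOP]). *Let $h:\mathbb R^2\to\mathbb R^2$ be Lipschitz, with $\nabla h=G(n)$ a.e. for some measurable $n:\mathbb R^2\to\mathbb S^1$. Then either $n$ is constant, or there are $y_0\in\mathbb R^2$ and a fixed sign such that*
$$n(y)=\pm\frac{y-y_0}{|y-y_0|}\quad\text{a.e.}$$

Appendix A derives this statement, in our normalization, from the theorem of [JOP].

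## 4. The polyconvex hull of the cone

Put $T(n)=M(P(n))$ and identify $\Lambda^4\mathbb R^4$ with $\mathbb R$.

**Lemma 4.1.** *For all $n,n'\in\mathbb S^1$,*
$$\det\big(G(n)-G(n')\big)\ge\tfrac12|n-n'|^4\qquad\text{and}\qquad T(n)\wedge T(n')\ge\tfrac{\alpha^2}2|n-n'|^4 .$$

*Proof.* Let $d=|n-n'|\le2$. Then $|n^3-n'^3|=d\,|3-d^2|$. The map $\eta\mapsto a\eta+b\bar\eta$ has determinant $|a|^2-|b|^2$, so
$$\det\big(G(n)-G(n')\big)=\tfrac94d^2-\tfrac14d^2(3-d^2)^2=\tfrac14d^4(6-d^2)\ge\tfrac12d^4 .$$
Since $\det A(n)=\alpha$,
$$T(n)\wedge T(n')=\alpha^2\det\begin{pmatrix}I&I\\G(n)&G(n')\end{pmatrix}=\alpha^2\det\big(G(n')-G(n)\big).\qquad∎$$

**Proposition 4.2.** *The function $g$ is continuous, polyconvex and positively $q$-homogeneous. Moreover, $0\le g(\xi)\le C|\xi|^q$, and $g(\xi)=0$ if and only if $\xi\in K$.*

*Proof.* Continuity and polyconvexity follow from the convexity of $\mathcal G$. The set $\mathcal K$ is invariant under $(\xi,\Theta)\mapsto(t\xi,t^2\Theta)$ for $t>0$, which gives the homogeneity and hence the upper bound. Clearly $g=0$ on $K$.

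Conversely, let $g(\xi)=0$, that is, $(\xi,M(\xi))\in\mathcal K$. There are finitely supported probability measures $\nu_j$ on $[0,\infty)\times\mathbb S^1$ such that
$$\int\lambda P(n)\,d\nu_j\to\xi,\qquad\int\lambda^2T(n)\,d\nu_j\to M(\xi).$$
One coordinate of $T(n)$ is $J(P(n))=\alpha>0$, so $\int\lambda^2d\nu_j$ is bounded. Along a subsequence, the projections of $\lambda\nu_j$ and $\lambda^2\nu_j$ onto $\mathbb S^1$ converge weakly to nonnegative measures $\mu_1$ and $\mu_2$. They satisfy
$$\xi=\int P\,d\mu_1,\qquad M(\xi)=\int T\,d\mu_2 .$$
The Cauchy–Schwarz inequality gives $(\int\psi\,d\mu_1)^2\le\int\psi^2d\mu_2$ for every continuous $\psi$. Thus $\operatorname{supp}\mu_1\subset\operatorname{supp}\mu_2$.

The $2$-vector $M(\xi)$ is simple. By Lemma 4.1,
$$0=M(\xi)\wedge M(\xi)\ge\frac{\alpha^2}2\iint|n-n'|^4\,d\mu_2(n)\,d\mu_2(n').$$
Hence the support of $\mu_2$ contains at most one point. The same is then true of $\mu_1$, and $\xi\in K$. ∎

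**Corollary 4.3.** *There are $C_1,C_2>0$ such that*
$$|\xi|^2\le C_1J(\xi)+C_2\,g(\xi)^{2/q}\qquad\text{for all }\xi\in\mathbb R^{4\times2}. \tag{4.1}$$

*Proof.* By homogeneity, it suffices to consider $|\xi|=1$. Since $J>0$ on $K\setminus\{0\}$, we can choose $C_1$ so that $C_1J\ge2$ on $K\cap\{|\xi|=1\}$. The compact set $\{|\xi|=1,\ C_1J(\xi)\le1\}$ misses $K$, so $g$ is bounded below on it by a positive constant. It remains to take $C_2$ large. ∎

## 5. Entire solutions of the differential inclusion

**Proposition 5.1.** *Let $v=(v_1,v_2)\in W^{1,2}_{\rm loc}(\mathbb R^2;\mathbb C^2)$ satisfy $\nabla v\in K$ a.e. Then either $v$ is affine, or*
$$v_1=y_0+c\,w(\cdot-x_0)\qquad\text{for some }x_0,y_0\in\mathbb R^2,\ c>0. \tag{5.1}$$

*Proof.* Write $\nabla v=\lambda P(n)$ with measurable $\lambda\ge0$ and $n$. We may assume that $v$ is not constant.

**Step 1. The map $v_1$ is a homeomorphism.** We have $\nabla v_1=\lambda A(n)$, so $v_1$ is quasiregular and not constant. By (Q1), it is continuous, its fibres are discrete, and $\lambda>0$ a.e. The matrix $\nabla v_1$ is symmetric and nonnegative, so $v_1$ is the gradient of a convex function. The fibres of such a gradient are convex. Being discrete, they contain at most one point. Thus $v_1$ is injective and (Q2) applies.

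**Step 2. The image of $v$ is a plane or a cone.** Let $h=v_2\circ v_1^{-1}$. By (Q2), $h\in W^{1,2}_{\rm loc}$, and $\nabla h=G(n\circ v_1^{-1})$ a.e. In particular $h$ is Lipschitz. By Proposition 3.2, either $n$ equals a constant $n_0$, or
$$n=\pm\frac{v_1-y_0}{|v_1-y_0|}\quad\text{a.e.}$$

**Step 3. The parametrization.** A planar Sobolev map whose gradient is a.e. a real multiple of $I$ is holomorphic with real derivative. It is therefore affine.

In the first case of Step 2, this applies to $A(n_0)^{-1}v_1$. Hence $\lambda$ is constant and $v$ is affine.

In the second case, note that $w^{-1}(y)=|y|^{1/\alpha-1}y$ is of class $C^1$, with gradient $|y|^{1/\alpha-1}A(y/|y|)^{-1}$. Since $A(-n)=A(n)$,
$$\nabla\big[w^{-1}(v_1-y_0)\big]=\lambda\,|v_1-y_0|^{1/\alpha-1}I .$$
Therefore $w^{-1}(v_1(x)-y_0)=\kappa(x-x_0)$ with $\kappa>0$. This is (5.1) with $c=\kappa^\alpha$. ∎

**Corollary 5.2.** *If $v$ is as in Proposition 5.1 and $|v(x)-v(y)|\le C|x-y|^\gamma$ for all $x,y\in\mathbb R^2$, then $v$ is constant.*

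*Proof.* A nonconstant affine map violates the bound at large distances, because $\gamma<1$. A map satisfying (5.1) violates it near $x_0$, because $\alpha<\gamma$. ∎

## 6. The a priori estimate

### 6.1. A Morrey inequality

For $x\in D$ let $d(x)=1-|x|$, and define
$$[v]=\sup\Big\{d(x)^{1+\gamma}\,\frac{|v(x)-v(y)|}{|x-y|^\gamma}:\ x\in D,\ 0<|x-y|\le\tfrac12d(x)\Big\}.$$

**Proposition 6.1.** *There is $C>0$ such that every $v\in W^{1,q}(D;\mathbb R^4)$ satisfies*
$$[v]\le C\Big(\int_D|\nabla v|+\Big(\int_Dg(\nabla v)\Big)^{1/q}\Big). \tag{6.1}$$

*Proof.* By Morrey's embedding, $[v]$ is finite for $v\in W^{1,q}(D)$. Both sides of (6.1) are positively $1$-homogeneous. If the statement fails, there are therefore $v_k\in W^{1,q}(D;\mathbb R^4)$ with
$$[v_k]=1,\qquad\int_D|\nabla v_k|\to0,\qquad\int_Dg(\nabla v_k)\to0 .$$

**Step 1. Rescaling.** Choose $x_k,y_k$ for which the quotient defining $[v_k]$ is at least $1/2$. Put $d_k=d(x_k)$, $r_k=|x_k-y_k|$ and $R_k=d_k/r_k\ge2$. For $z\in D_{R_k}$, set
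$$\tilde v_k(z)=d_k^{1+\gamma}r_k^{-\gamma}\big(v_k(x_k+r_kz)-v_k(x_k)\big).$$
Then
$$\tilde v_k(0)=0,\qquad\max_{|z|=1}|\tilde v_k(z)|\ge\tfrac12. \tag{6.2}$$
On the disc of radius $3d_k/4$ about $x_k$ we have $d\ge d_k/4$. Any segment in this disc splits into twelve equal pieces of length at most $d_k/8$, and the bound $[v_k]=1$ applies to each piece. Hence, with an absolute constant $C$,
$$|\tilde v_k(z)-\tilde v_k(z')|\le C|z-z'|^\gamma\qquad\text{for }z,z'\in D_{3R_k/4}. \tag{6.3}$$
Since $q(1-\gamma)=2$ and $d_k\le1$, a change of variables gives
$$\int_{D_{R_k}}|\nabla\tilde v_k|\le R_k^{1+\gamma}\int_D|\nabla v_k|,\qquad\int_{D_{R_k}}g(\nabla\tilde v_k)\le\int_Dg(\nabla v_k). \tag{6.4}$$

**Step 2. The radii $R_k$ tend to infinity.** Suppose they are bounded along a subsequence. By (6.2) and (6.3), a further subsequence of $(\tilde v_k)$ converges uniformly on $D_{3/2}$. By the first inequality in (6.4), the limit is constant. This contradicts (6.2).

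**Step 3. Passage to the limit.** A subsequence of $(\tilde v_k)$ now converges locally uniformly to a map $v:\mathbb R^2\to\mathbb R^4$. This map is nonconstant and satisfies (6.3) on the whole plane.

Fix $\eta\in C_c^\infty(\mathbb R^2)$. By (4.1) and (3.1), for large $k$,
$$\int\eta^2|\nabla\tilde v_k|^2\le2C_1\int|\eta|\,|\nabla\eta|\,|\tilde v_k|\,|\nabla\tilde v_k|+C_2\int\eta^2g(\nabla\tilde v_k)^{2/q}.$$
Young's inequality and (6.4) show that $(\tilde v_k)$ is bounded in $W^{1,2}$ on every disc. By Lemma 3.1 and (6.4), $g(\nabla v)=0$ a.e. Proposition 4.2 gives $\nabla v\in K$ a.e., which contradicts Corollary 5.2. ∎

### 6.2. The cost of removing the singularity

**Corollary 6.2.** *If $v_k\in W^{1,q}(D;\mathbb R^4)$ and $v_k\to U$ in $L^1(D)$, then*
$$\int_D\big(|\nabla v_k|+g(\nabla v_k)\big)\to\infty .$$

*Proof.* Otherwise, by (6.1), a subsequence has bounded $\gamma$-Hölder seminorms on $D_{1/8}$. Then $U$ would be $\gamma$-Hölder continuous there, which is false. ∎

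**Proposition 6.3.** *For every $R\ge1$ there is $\delta>0$ with the following property. If $v\in W^{1,2}_{\rm loc}(\mathbb R^2;\mathbb R^4)$ equals $U$ outside $D_R$ and $v|_D\in W^{1,q}(D)$, then*
$$\int_{\mathbb R^2}g(\nabla v)\ge\delta .$$

*Proof.* Suppose that $v_k$ are such maps and $\int g(\nabla v_k)\to0$. We have
$$\int_{D_{2R}}J(\nabla v_k)=\int_{D_{2R}}J(\nabla U),$$
so (4.1) bounds $(v_k)$ in $W^{1,2}(D_{2R})$. A subsequence converges to some $v$, weakly in $W^{1,2}_{\rm loc}(\mathbb R^2)$ and strongly in $L^1(D)$. Moreover, $v=U$ outside $D_R$.

By Lemma 3.1 and Proposition 4.2, $\nabla v\in K$ a.e. The map $v$ is not affine, so (5.1) holds. Comparing $|\nabla v_1|$ with $|\nabla w|$ outside $D_R$ gives $x_0=0$ and $c=1$. The set $\{v_1=w\}$ is nonempty, so $y_0=0$ as well. Thus $v_1=w$, which is not $\gamma$-Hölder continuous near $0$.

On the other hand, (6.1) bounds the $\gamma$-Hölder seminorms of $v_k$ on $D_{1/8}$, and this bound passes to $v$. We have reached a contradiction. ∎

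## 7. Proofs of the main results

### 7.1. Proof of Theorem 1

Let $f$ be given by (2.3). By (2.2) and Proposition 4.2, it has the required growth, smoothness and polyconvexity. Choose a smooth map $\widetilde U:\mathbb R^2\to\mathbb R^4$ equal to $U$ outside $D$, and set
$$u_*(x)=\chi(x'')\,U(x'),\qquad\varphi(x)=\chi(x'')\,\widetilde U(x').$$
These maps agree outside $Z$, so $u_*\in W^{1,p}_\varphi(\Omega)$. Since $K$ is a cone and $\chi\ge0$, we have $\nabla u_*^\flat\in K$ a.e. in $\mathbb R^N$.

**Step 1. The upper bound.** By (2.2), $g_1(t\nabla u_*^\flat)\le2^q$. Hence $E_\Omega(tu_*)\le Ct^p$ for $t\ge1$. The minimum over $W^{1,p}_{t\varphi}(\Omega)$ is attained, by coercivity and Lemma 3.1.

**Step 2. The lower bound.** Fix $R$ such that $\overline\Omega\subset\{|x|<R\}$, and let $\delta$ be given by Proposition 6.3. We claim that, for all $t>0$,
$$\int_\Omega g(\nabla v^\flat)\ge\delta\,|Q|\,t^q\qquad\text{whenever }v\in W^{1,p}_{t\varphi}(\Omega)\text{ and }\mathcal H^{N-2}(\Sigma_q(v))=0. \tag{7.1}$$

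Extend $v$ by $t\varphi$. Outside $\Omega$ we then have $v=tu_*$, and so $g(\nabla v^\flat)=0$ a.e. there. Let $S$ be the projection of $\Sigma_q(v)\cap Z$ onto $\mathbb R^{N-2}$. It is a compact null set, and it is empty if $N=2$. For every $x''\in Q\setminus S$, the gradient $\nabla v$ is $q$-integrable near $\overline D\times\{x''\}$.

By Fubini's theorem, for a.e. $x''\in Q$, the first four components of $t^{-1}v(\cdot,x'')$ therefore satisfy the assumptions of Proposition 6.3. For these $x''$,
$$\int_{\mathbb R^2}g\big(\nabla v^\flat(x',x'')\big)\,dx'\ge\delta t^q .$$
Integration over $Q$ proves (7.1).

Since $f(\xi)\ge g(\xi^\flat)$, Steps 1 and 2 give (i). They also give (ii), as soon as $\delta|Q|t^q>Ct^p$.

**Step 3. Proof of (iii).** Suppose that $E_\Omega(u_k)$ is bounded along a subsequence. After a further extraction, for a.e. $x''\in Q$, the first four components of $u_k(\cdot,x'')$ belong to $W^{1,q}(D)$ and converge to $U$ in $L^1(D)$. By Corollary 6.2, the energies of these slices tend to infinity. Fatou's lemma then contradicts the bound on $E_\Omega(u_k)$. ∎

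**Remark 7.1.** The gap is stable under perturbations of the boundary datum. Consider the datum $t(\varphi+\psi)$, where $\psi$ has Lipschitz constant $\eta\le1$. After subtracting a constant and multiplying by a fixed cut-off equal to $1$ near $\partial\Omega$, we may assume that $|\nabla\psi|\le C\eta$ and that $\psi$ vanishes near $Z$ and for $|x|\ge R$. The gradient of $u_*$ is bounded on the support of $\psi$, so the definition of $g$ gives
$$\int_{\mathbb R^N}g\big(\nabla(u_*+\psi)^\flat\big)\le C\eta^{q/2}.$$
Steps 1 and 2 now yield the upper bound $C(t^p+\eta^{q/2}t^q)$ and the lower bound $(\delta|Q|-C\eta^{q/2})t^q$. The gap thus persists for small $\eta$ and large $t$.

### 7.2. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* Suppose that $p<q$ and $q\ge2$. If $q=2$, Example 2.1 gives a gap. If $q>2$, apply Theorem 1 with $\max(p,2)$ in place of $p$. The resulting integrand also satisfies $(G_{p,q})$.

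If $p=q$, then $E_B$ is continuous on $W^{1,p}_\varphi(B)$, where Lipschitz maps are dense. So there is no gap.

Finally, let $q<2$. It is classical that $f$ is then convex, and we recall why. At each point, $f$ is touched from below by an affine function of the minors. Suppose that this polynomial has degree at least two. By $(G_{p,q})$, its leading homogeneous part is nonpositive. That part is also harmonic and vanishes at $0$, so it is zero, which is absurd. Hence $f$ has an affine supporting function at each point. Lemma B.1 now excludes the gap. ∎

*Proof of Theorem 3.* Take $\Omega=B$, and let $u_*$ and $\varphi$ be as in Section 7.1. For $\varepsilon>0$, put
$$\phi(x)=x+\varepsilon\varphi(x),\qquad y_*(x)=x+\varepsilon u_*(x).$$
For small $\varepsilon$, the map $\phi$ is an orientation-preserving diffeomorphism of $\overline B$ onto its image. With $n=x'/|x'|$ and $\tau=\varepsilon\chi|x'|^{\alpha-1}\ge0$, we have
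$$\nabla y_*=L+\varepsilon\,U\otimes\nabla\chi,\qquad L=\begin{pmatrix}I+\tau A(n)&0&0\\ \tau G(n)A(n)&I&0\\0&0&I_{N-4}\end{pmatrix}.$$
As $A(n)$ is positive definite, $\det L\ge1$. Moreover, $(I+\tau A)^{-1}$ and $\tau A(I+\tau A)^{-1}$ have operator norm at most $1$, so $L^{-1}$ is bounded independently of $\tau$ and $n$. We can therefore fix $\varepsilon$ so small that $\det\nabla y_*\ge1/2$ a.e. in $B$.

For $t>0$, define
$$f(\xi)=|\xi|^p+(\det\xi)^{-s}+g_1\big(t(\xi-I)^\flat\big)\qquad\text{if }\det\xi>0,$$
and $f(\xi)=+\infty$ otherwise. This integrand has the stated properties, and $E_B(\phi)<\infty$. Since $p>N$, a minimizer exists by the weak continuity of minors [B1].

By (2.2), $E_B(y_*)$ is bounded independently of $t$. On the other hand, let $y\in W^{1,p}_\phi(B)\cap W^{1,q}_{\rm loc}(B)$. Applying (7.1) to the map $x\mapsto t(y(x)-x)$ gives $E_B(y)\ge\delta|Q|(t\varepsilon)^q$. This proves the gap for large $t$.

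For the last assertion we use [B2, Theorem 2]. In our setting it states that a map $y\in W^{1,p}_\phi(B)$, with $p>N$ and $\det\nabla y>0$ a.e., is a homeomorphism of $B$ onto $\phi(B)$ provided that
$$\int_B|(\nabla y)^{-1}|^r\det\nabla y<\infty\qquad\text{for some }r>N.$$
If $p\ge2N^2$ and $s\ge2N$, every map of finite energy satisfies this condition with $r=N+1$, because
$$|\xi^{-1}|^{N+1}\det\xi\le C|\xi|^{N^2-1}(\det\xi)^{-N}\le C\big(|\xi|^{2N^2-2}+(\det\xi)^{-2N}\big).\qquad∎$$

## Appendix

### A. Proof of Proposition 3.2

We use the following theorem of Jabin, Otto and Perthame [JOP].

> Let $b:\mathbb R^2\to\mathbb S^1$ be measurable, and suppose that $e\cdot\nabla\mathbf 1_{\{b\cdot e>0\}}=0$ in $\mathcal D'(\mathbb R^2)$ for every $e\in\mathbb S^1$. Then either $b$ is constant, or $b(y)=\pm i\,(y-y_0)/|y-y_0|$ for some $y_0$.

We verify its hypothesis for $b=-in$, following the strategy of [LP, LLP]. Let $\partial$ and $\bar\partial$ be the Wirtinger derivatives. From $\partial h=\frac32n$ and $\bar\partial h=-\frac12n^3$ we obtain
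$$3\bar\partial n+\partial(n^3)=0. \tag{A.1}$$

**Step 1. Fractional regularity.** Write $\Delta_ah=h(\cdot+a)-h$, so that $|\Delta_ah|\le C|a|$. Let $\eta\in C_c^\infty$ be nonnegative. By Lemma 4.1 and (3.1),
$$\int\eta^4|\Delta_an|^4\le2\int\eta^4\det\nabla\Delta_ah\le C|a|\int\eta\,|\Delta_an| .$$
Hölder's inequality gives $\|\eta\,\Delta_an\|_{L^4}\le C|a|^{1/3}$.

Let $\varrho_\varepsilon$ be a standard mollifier. Omitting the index $\varepsilon$, set
$$z=n*\varrho_\varepsilon,\qquad V=1-|z|^2,\qquad\omega=\Big(\frac1{\pi\varepsilon^2}\int_{D_\varepsilon}|\Delta_an|^4\,da\Big)^{1/4}\le2 .$$
Then $|\nabla z|\le C\omega/\varepsilon$, and $\|\omega\|_{L^4}\le C\varepsilon^{1/3}$ on bounded sets. As $\varepsilon\to0$, it follows that
$$\omega^3/\varepsilon\ \text{ is bounded in }L^{4/3}_{\rm loc},\qquad\omega^4/\varepsilon\to0\ \text{ in }L^1_{\rm loc}. \tag{A.2}$$

**Step 2. The mollified equation.** Fix $y$, put $\zeta(a)=n(y-a)-z(y)$, and denote by $\langle\cdot\rangle$ the average against $\varrho_\varepsilon(a)\,da$. Then $\langle\zeta\rangle=0$, and $\langle|\zeta|^j\rangle\le C\omega^j$ for $j=2,3$. The identity $|z+\zeta|=1$ reads
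$$V=\bar z\zeta+z\bar\zeta+|\zeta|^2 .$$
Averaging gives $V=\langle|\zeta|^2\rangle\le C\omega^2$. Multiplying by $z\zeta$ and averaging gives $\langle\zeta^2\rangle=-z^2V+O(\omega^3)$. Therefore $n^3*\varrho_\varepsilon=z^3-3z^3V+O(\omega^3)$, and (A.1) becomes
$$X:=\bar\partial z+z^2\partial z=\partial\big(z^3V+O(\omega^3)\big).$$
Multiply this by a polynomial $\Psi=\Psi(z,\bar z)$. The product rule and (A.2) yield
$$\Psi X+z^3V\,\partial\Psi\to0\qquad\text{in }\mathcal D', \tag{A.3}$$
where $\partial\Psi$ is the derivative of the composite function.

**Step 3. The defect vanishes.** By (A.2), along a subsequence, $V\partial z\rightharpoonup\mu$ and $V\bar\partial z\rightharpoonup\nu$ in $L^{4/3}_{\rm loc}$. Since $z\to n$ boundedly a.e., we can pass to the limit in the products of these terms with polynomials in $z$ and $\bar z$.

First take $\Psi=V$ in (A.3). By (A.2),
$$z^3V\partial V=\tfrac12\partial(z^3V^2)-\tfrac32z^2V^2\partial z\to0,$$
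so $\nu=-n^2\mu$.

Next, $V\partial V=\frac12\partial(V^2)\to0$, while $V\partial V=-\bar zV\partial z-zV\partial\bar z$. Hence $\bar n\mu+n\bar\nu=0$. Together with $\nu=-n^2\mu$, this shows that $\mu$ is real.

Finally take $\Psi=\bar z^2$. Then (A.3) gives $\bar z^2X\to-2n^2\bar\nu=2\bar\mu$. On the other hand, a direct computation gives
$$\bar z^2X=-\bar\partial(\bar zV)-(1-2V)\,\bar\partial\bar z+(1-V)^2\,\partial z\ \to\ \partial n-\overline{\partial n}+2\bar\mu-2\mu .$$
Thus $\partial n-\overline{\partial n}=2\mu$. The left-hand side is purely imaginary and the right-hand side is real. We conclude that $\mu=\nu=0$ and $\partial n=\bar\partial\bar n$.

**Step 4. The kinetic equation.** We claim that
$$\frac{\bar\partial(n^k)}k+\frac{\partial(n^{k+2})}{k+2}=0\qquad\text{for every odd }k\in\mathbb Z. \tag{A.4}$$
For $k\ge1$, use (A.3) with $\Psi=z^{k-1}$ and the fact that $\mu=0$. The case $k=-1$ was obtained in Step 3. The cases $k\le-3$ follow by conjugation.

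Fix $e\in\mathbb S^1$. For odd $\ell\ge1$, let
$$\sigma_\ell=\sum_{k\text{ odd},\ |k|\le \ell}\frac{(\bar en)^k}k .$$
These are the Fourier sums of a square wave, so they converge pointwise and boundedly to $\frac{i\pi}2\operatorname{sgn}\operatorname{Im}(\bar en)$. Since $e\cdot\nabla=e\partial+\bar e\bar\partial$, the identities (A.4) cancel all terms of $e\cdot\nabla\sigma_\ell$ except two. Those two are derivatives of functions bounded by $1/\ell$. Hence $\operatorname{sgn}\operatorname{Im}(\bar en)$ is invariant in the direction $e$.

As $\operatorname{Im}(\bar en)=b\cdot e$, the field $b=-in$ satisfies the hypothesis of the theorem of [JOP]. The proposition follows. ∎

### B. Convex integrands on a ball

**Lemma B.1.** *Let $f:\mathbb R^{m\times N}\to[0,\infty)$ be convex, $\varphi$ Lipschitz, and $B$ a ball. Then the infima of $E_B$ over $W^{1,1}_\varphi(B)$ and $W^{1,\infty}_\varphi(B)$ coincide.*

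*Proof.* This is the classical dilation argument. We may assume that $B$ is the unit ball. Let $u\in W^{1,1}_\varphi(B)$ have finite energy, and extend it by $\varphi$. With $\kappa=1-2\varepsilon$, put $S_\varepsilon v=\varrho_\varepsilon*\big(\kappa v(\cdot/\kappa)\big)$. For $0<\theta<1$, the map
$$u_{\theta,\varepsilon}=\varphi+\theta S_\varepsilon(u-\varphi)$$
belongs to $W^{1,\infty}_\varphi(B)$. By convexity,
$$f(\nabla u_{\theta,\varepsilon})\le\theta f(\nabla S_\varepsilon u)+(1-\theta)f\Big(\frac{\nabla\varphi-\theta\nabla S_\varepsilon\varphi}{1-\theta}\Big).$$
We estimate the first term by Jensen's inequality. In the second, the argument of $f$ is bounded and converges in measure to $\nabla\varphi$ as $\varepsilon\to0$. Therefore
$$\limsup_{\varepsilon\to0}E_B(u_{\theta,\varepsilon})\le\theta E_B(u)+(1-\theta)E_B(\varphi).$$
It remains to let $\theta\to1$. ∎
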